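# Instance-optimal matrix sparsification in Schatten norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a matrix $A$ and a budget $s$, we seek the matrix with at most $s$ nonzero entries that is closest to $A$ in the Schatten $p$-norm. For every $2\le p\le\infty$, including the spectral norm, an explicit convex program determines the optimal error up to an absolute constant. A deterministic polynomial-time algorithm achieves this error with at most $s$ entries. With $O(s/\delta^2)$ entries it achieves $1+\delta$ times the optimum. For $p<2$, the trivial approximation ratio $n^{1/p-1/2}$ is essentially optimal, assuming subexponential hardness of learning parity with noise or of learning with errors. We also determine the worst-case size of spectral-norm sparsifiers, in terms of numerical sparsity and stable rank, up to a constant factor.

## 1. Introduction

Write $\|X\|_p$ for the Schatten $p$-norm, $\|X\|=\|X\|_\infty$ for the spectral norm, and $\operatorname{nnz}(X)$ for the number of nonzero entries. For $A\in\mathbb R^{m\times n}$ define
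$$\operatorname{opt}_p(A,s)=\min_{\operatorname{nnz}(S)\le s}\|A-S\|_p,\qquad 
\operatorname{sp}_p(A,t)=\min_{\|A-S\|_p\le t}\operatorname{nnz}(S).$$

Krauthgamer and Sapir [KS] showed that sparsifiability in one Schatten norm does not imply sparsifiability in another. They present this as a first step towards characterizing which matrices can be sparsified for each $p$. They call that problem wide open for $p\neq2$, even for $p=\infty$. We solve it up to constants for $p\ge2$. For $p<2$ we rule out an efficiently computable solution under standard cryptographic assumptions.

### 1.1 Previous results

**Worst-case bounds.** Achlioptas and McSherry [AM] began the study of spectral-norm sparsification. Let $\operatorname{sr}(A)=\|A\|_2^2/\|A\|^2$ be the stable rank. Let $\operatorname{ns}(A)$, the numerical sparsity, be the largest squared ratio of $\ell_1$-norm to $\ell_2$-norm among the nonzero rows and columns.

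For $n\times n$ matrices, the best general bound I know is due to Braverman, Krauthgamer, Krishnan and Sapir [BKKS], building on [AKL]:
$$\operatorname{sp}_\infty(A,\epsilon\|A\|)=O\Big(\epsilon^{-2}\operatorname{ns}(A)\operatorname{sr}(A)\log n+\epsilon^{-1}\sqrt{n\operatorname{ns}(A)\operatorname{sr}(A)}\,\log n\Big).$$
They prove it tight up to logarithms when $\operatorname{sr}(A)=\Theta(n)$, and leave smaller stable rank open. Zouzias [Z] obtained $O(\epsilon^{-2}n\operatorname{sr}(A)\log n)$ entries deterministically.

**Bounds relative to the optimum.** The guarantees I know lose a polynomial factor in error or in sparsity. Keeping the $s$ largest entries is optimal for $p=2$, and so has approximation ratio $n^{|1/p-1/2|}$ in general. For $2<p<\infty$, Temlyakov's theorem on greedy approximation [T, Theorem 2.7], applied to matrix units, gives error $O(\operatorname{opt}_p(A,s))$ with $O_p(s^{2-2/p}\log(s+1))$ entries.

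### 1.2 New results

A *line* is a row or a column. A position $e=ij$ is viewed as an edge joining row $i$ and column $j$. The product $\circ$, quotients and square roots of rectangular matrices are entrywise, with $0/0=0$. Define the norm
$$[X]_p=\max\Big\{\big\|(\text{Euclidean norms of the rows})\big\|_{\ell_p},\ \big\|(\text{Euclidean norms of the columns})\big\|_{\ell_p}\Big\}.$$

Our program has variables $w\in[0,1]^{m\times n}$ and $B\in\mathbb R^{m\times n}$, with $B_e=0$ whenever $w_e=0$. If entry $e$ is set to $B_e/w_e$ with probability $w_e$ and to zero otherwise, its mean squared error is
$$V_e=(A_e-B_e)^2+\frac{1-w_e}{w_e}B_e^2=(1-w_e)A_e^2+\frac{(w_eA_e-B_e)^2}{w_e}.\tag{1}$$
Call $(B,w)$ *$t$-feasible* if

- **(R1)** $\|A-B\|_p\le t$;
- **(R2)** $[\sqrt V\,]_p\le t$;
- **(R3)** $w_e=1$ whenever $|A_e|>t$, and, if $p<\infty$, $\ \sum_e(1-w_e)|A_e|^p\le t^p$.

Let $\operatorname{sp}^*_p(A,t)$ be the minimum of $\sum_e w_e$ over $t$-feasible pairs. For $p\geq 2$ this is a convex program. Indeed, $V_e=A_e^2-2A_eB_e+B_e^2/w_e$ is convex, and $[\sqrt V]_p^2$ is the larger of the $\ell_{p/2}$-norms of the row sums and column sums of $V$.

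Below, $C$ is an absolute constant, independent of $p$ and of the dimensions.

**Theorem 1 (characterization).** For all $A$, $2\le p\le\infty$, $t>0$ and $0<\delta\le1$,
$$\operatorname{sp}^*_p(A,t)\le \operatorname{sp}_p(A,t),\qquad 
\operatorname{sp}_p(A,Ct)\le\lceil \operatorname{sp}^*_p(A,t)\rceil,\qquad
\operatorname{sp}_p(A,(1+\delta)t)\le \frac{C}{\delta^2}\operatorname{sp}^*_p(A,t).$$

**Theorem 2 (algorithms).** Fix a rational $p\ge2$ or $p=\infty$. Given a rational matrix $A$, an integer $s\ge0$ and $\delta\in(0,1]$, one can compute each of the following deterministically, in time polynomial in the input size and $1/\delta$:

- (a) a matrix $S$ with $\operatorname{nnz}(S)\le s$ and $\|A-S\|_p\le C\operatorname{opt}_p(A,s)$;
- (b) a matrix $S$ with $\operatorname{nnz}(S)\le Cs/\delta^2$ and $\|A-S\|_p\le(1+\delta)\operatorname{opt}_p(A,s)$.

For the spectral norm, some constant loss in (a) is necessary unless P = NP.

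**Theorem 3.** For 0/1 matrices, it is NP-hard to distinguish $\operatorname{opt}_\infty(A,s)\le\sqrt2$ from $\operatorname{opt}_\infty(A,s)\ge(1+\sqrt5)/2$.

For $p<2$ we reduce from *learning with errors* (LWE). One has access to independent samples $(x,z)\in\mathbb Z_q^N\times\mathbb Z_q$ with $x$ uniform. One must decide whether $z$ is independent and uniform, or $z=\langle x,y\rangle+\xi$. Here $y$ is a fixed, uniformly random secret, and $\xi$ is fresh noise from a known, efficiently samplable distribution on $\mathbb Z$. Call $2\,\mathbb E|\xi|/q$ the *noise rate*. The case $q=2$ with Bernoulli noise is *learning parity with noise* (LPN).

**Theorem 4 (hardness below 2).** Fix $0<p<2$ and $\gamma>0$. Suppose a randomized polynomial-time algorithm, given $A\in\{\pm1\}^{n\times n}$ and $s$, returns with probability at least $2/3$ a number $v$ with
$$\operatorname{opt}_p(A,\beta s)\le v\le n^{1/p-1/2-\gamma}\operatorname{opt}_p(A,s).$$

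- (a) If $\beta\ge1$ is constant, then LPN with some constant positive noise rate can be solved in time $2^{O(\sqrt N\log N)}$.
- (b) If $\beta=(\log n)^a$ with $a>0$ fixed, then LWE with any power-of-two modulus $q\le N^{O(1)}$ and noise rate at most $N^{-a}$ can be solved in time $2^{\sqrt N(\log N)^{O(1)}}$.

An algorithm that finds a sparsifier with these parameters also provides such a $v$. The best known running time for constant-noise LPN is $2^{O(N/\log N)}$ [BKW]. Part (b) includes Gaussian noise in the regime of Regev's reduction from worst-case lattice problems [R]. So, under the usual subexponential hardness assumptions, the best polynomial-time approximation ratio is $O(1)$ for $p\ge2$ and $n^{1/p-1/2-o(1)}$ for $p<2$.

Finally, we settle the sparsity question left open in [BKKS].

**Theorem 5 (worst case).** For every nonzero $A$ and $\epsilon>0$, one can find in deterministic polynomial time a matrix $S$ with
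$$\|A-S\|\le\epsilon\|A\|,\qquad \operatorname{nnz}(S)\le C\epsilon^{-2}\operatorname{ns}(A)\operatorname{sr}(A).$$
Conversely, let $4\le k\le n$, $2\le r\le n$ and $0<\epsilon\le1/100$. Some $n\times n$ matrix with $\operatorname{ns}(A)\le k$ and $\operatorname{sr}(A)\le r$ requires $\Omega(\min\{n^2,kr/\epsilon^2\})$ entries.

The constants are not optimized, and our algorithms are slower than the linear-time sampler of [BKKS].

### 1.3 Sources of the ideas

The program is a perspective relaxation [FG]. Constraint (R3) and Lemma 9 adapt ideas from scheduling [ST, AE]. Lemma 6 is a degree-weighted form of the barrier method [BSS]. Its spectral conclusion also follows from recent algorithms for Kadison–Singer [EJ, JSS], but we need an additional vector constraint and give an elementary proof.

Sparsifying by repeated partial signing is due to Reis and Rothvoss [RR]. The squared $\ell_1$-norms of lines in Lemma 7 appear in the sampling distributions of [AKL, BKKS]. Theorem 4 uses interpolation on typical inputs, as in Alman–Williams [AW] and Daniely [D], together with the counting method of [AFR].

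**Notation.** We write $X_F$ for $X$ with the entries outside $F$ set to zero, $w(F)=\sum_{e\in F}w_e$, and $|a|$ for the Euclidean norm of a vector. The vectors $\mathbf e_v$ form a standard basis indexed by lines.

## 2. Partial signing

**Lemma 6.** Let $X$ be supported in a set $F$ of positions, and suppose its lines have Euclidean norm at most $\sigma$. Let $(a_e)_{e\in F}$ be vectors. One can find $y\in\{0,\pm1\}^F$, with at least $|F|/4$ coordinates equal to $-1$, such that
$$\|y\circ X\|\le52\sigma,\qquad \Big|\sum_e y_ea_e\Big|^2\le12\sum_e|a_e|^2 .$$

*Proof.* Let $N=|F|\ge1$. By scaling, it suffices to assume $\sigma=1$ and $\sum|a_e|^2\le1$, and to prove the bounds $52$ and $12$.

We use symmetric matrices indexed by lines. Let $W$ be diagonal with $W_{vv}=\deg_F(v)/(2N)$, so $\operatorname{tr}W=1$. For $e=ij$ put
$$\Delta_e=X_e(\mathbf e_i\mathbf e_j^\top+\mathbf e_j\mathbf e_i^\top),\qquad Z=\sum_e y_e\Delta_e.$$
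The largest eigenvalue of $Z$ is $\|y\circ X\|$. For $Z\prec uI$ define
$$\Psi=\operatorname{tr}\big(W(uI-Z)^{-1}\big)+\frac1{288}\Big|\sum_e y_ea_e\Big|^2 .$$

Start with $y=0$ and $u=48$, so that $\Psi=1/48$. We perform $\lceil N/2\rceil$ steps. Each step raises $u$ by $4/N$, signs one new position, preserves $Z\prec uI$, and raises $\Psi$ by at most $1/(48N)$. Thus $\Psi\le1/24$ and $u\le52$ throughout, which gives both bounds. At the end, replace $y$ by $-y$ if necessary to obtain enough negative signs.

*Raising $u$.* Put $G_0=(uI-Z)^{-1}$, $G=((u+4/N)I-Z)^{-1}$ and $Q=GWG$. Since $G_0-G=\frac4NG_0G\succeq\frac4NG^2$, raising $u$ lowers $\Psi$ by at least $\frac4N\operatorname{tr}Q$.

*Choosing a position.* For $e=ij\in F$ put $g_e=G_{ii}+G_{jj}$ and $k_e=X_e^2(Q_{ii}+Q_{jj})$. Then
$$\sum_e g_e=2N\operatorname{tr}(WG)\le \frac N{12},\qquad \sum_e k_e\le\operatorname{tr}Q,\qquad\sum_e|a_e|^2\le1.$$
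By Markov's inequality, each of the conditions
$$g_e\le\tfrac12,\qquad k_e\le\tfrac6N\operatorname{tr}Q,\qquad|a_e|^2\le\tfrac6N$$
fails for at most $N/6$ positions. More than $N/2$ positions are unsigned, so some unsigned $e=ij$ satisfies all three.

*Choosing its sign.* Let $P$ be the coordinate projection onto $\{i,j\}$, and let $M=G^{1/2}\Delta_eG^{1/2}$. Since $-P\preceq\Delta_e\preceq P$, we have $\|M\|\le\operatorname{tr}(PG)=g_e\le1/2$. So both signs keep $Z$ strictly below the new barrier. The average of the two new resolvents is
$$G^{1/2}(I-M^2)^{-1}G^{1/2}\preceq G+\tfrac43G\Delta_eG\Delta_eG.$$
Moreover, $\Delta_eG\Delta_e=\Delta_e(PGP)\Delta_e\preceq g_eX_e^2P$. Hence the trace term increases on average by at most $\frac43g_ek_e\le\frac4N\operatorname{tr}Q$, which raising $u$ has paid for. The vector term increases on average by $|a_e|^2/288\le1/(48N)$. Choose the sign with the smaller potential. ∎

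## 3. Sparsification without logarithms

Let $d_v(B)$ be the $\ell_1$-norm of line $v$ of $B$, and put
$$\Phi(B)=\sum_v d_v(B)^2=\sum_{e=ij}|B_e|\big(d_i(B)+d_j(B)\big).$$

**Lemma 7.** Let $C_1=5000$. For every $B$ and every integer $K\ge1$, one can find $S$ with $\operatorname{supp}S\subseteq\operatorname{supp}B$, $\operatorname{nnz}(S)<K$ and
$$\|B-S\|\le C_1\sqrt{\Phi(B)/K}.$$

*Proof.* Write $\Phi=\Phi(B)$, which we may assume positive, and $\kappa=\sqrt K/400$. If $\kappa<1$, take $S=0$, since $\|B\|\le\|B\|_2\le\sqrt\Phi$. Assume $\kappa\ge1$.

First delete all entries $ij$ with $d_i(B)+d_j(B)\le\tau:=\sqrt\Phi/\kappa$. Every line of the deleted matrix has $\ell_1$-norm at most $\tau$, so its spectral norm is at most $\tau$. The absolute values of the remaining entries sum to at most $\Phi/\tau=\kappa\sqrt\Phi$.

For the current matrix $Y$, introduce one extra coordinate $0$ and define
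$$a_{ij}=|Y_{ij}|(\mathbf e_i+\mathbf e_j+\kappa^{-1}\mathbf e_0),\qquad 
\nu(Y)=\Big|\sum_e a_e\Big|=\Big(\Phi(Y)+\kappa^{-2}\big(\textstyle\sum_e|Y_e|\big)^2\Big)^{1/2}.$$
After the deletion, $\nu(Y)\le\sqrt{2\Phi}$.

While $N=\operatorname{nnz}(Y)\ge K$, perform the following round. Write $\nu=\nu(Y)$. Let $F$ consist of the nonzero positions $e=ij$ satisfying
$$|Y_e|\big(d_i(Y)+d_j(Y)\big)\le4\nu^2/N\qquad\text{and}\qquad|Y_e|\le4\kappa\nu/N .$$
The left sides sum to at most $\nu^2$ and $\kappa\nu$ respectively, so $|F|\ge N/2$. For each nonzero line $v$,
$$\sum_{e\in F,\ e\ni v}Y_e^2\le\sum_{e\ni v}|Y_e|\frac{4\nu^2}{N\,d_v(Y)}=\frac{4\nu^2}N .$$
Also $\sum_F|a_e|^2\le3\sum_FY_e^2\le12\kappa^2\nu^2/N$.

Apply Lemma 6 to $Y_F$ and these vectors, and replace $Y$ by $Y'=Y+y\circ Y$. Since $|Y'_e|=(1+y_e)|Y_e|$, we obtain
$$\operatorname{nnz}(Y')\le\tfrac78N,\qquad\|Y'-Y\|\le\frac{104\,\nu}{\sqrt N},\qquad\nu(Y')\le\nu\Big(1+\frac{12\kappa}{\sqrt N}\Big).$$

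Summing over all rounds,
$$\sum N^{-1/2}\le \frac{K^{-1/2}}{1-\sqrt{7/8}}\le\frac{16}{\sqrt K}.$$
Therefore $\nu\le\sqrt{2\Phi}\,e^{192/400}\le2.3\sqrt\Phi$ throughout. The total error is at most $(400+104\cdot2.3\cdot16)\sqrt{\Phi/K}\le C_1\sqrt{\Phi/K}$. ∎

A diagonal scaling transfers both lemmas to Schatten norms.

**Lemma 8.** Let $2\le p\le\infty$.

- (a) Let $w\ge0$, let $B$ vanish wherever $w$ does, and let $k\ge0$ be an integer. One can find $S$ with $\operatorname{supp}S\subseteq\operatorname{supp}B$, $\operatorname{nnz}(S)\le k$ and
$$\|B-S\|_p\le4C_1\sqrt{\frac{\sum_e w_e}{k+1}}\ \big[B/\sqrt w\,\big]_p .$$
- (b) For every $B$ and every set $F$ of positions, one can find $y\in\{0,\pm1\}^F$, with at least $|F|/4$ coordinates equal to $-1$, such that $\|y\circ B\|_p\le104\,[B_F]_p$.

*Proof.* Put $U=B/\sqrt w$ in (a) and $U=B_F$ in (b). Let $\rho_v$ be the Euclidean norm of line $v$ of $U$, and let $\lambda_{ij}=\max(\rho_i,\rho_j)$. Every line of $U/\lambda$ has Euclidean norm at most 1.

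Split the positions into $P_1=\{ij:\rho_i\ge\rho_j\}$ and its complement $P_2$. If $X$ is supported in $P_1$, then $\lambda\circ X=\operatorname{diag}(\rho_i)X$. If it is supported in $P_2$, then $\lambda\circ X=X\operatorname{diag}(\rho_j)$. In either case,
$$\|\lambda\circ X\|_p\le[U]_p\,\|X\|.\tag{2}$$

(a) Let $X$ be the restriction of $B/\lambda$ to $P_1$ or to $P_2$. By Cauchy–Schwarz,
$$d_v(X)^2\le\Big(\sum_{e\ni v}w_e\Big)\Big(\sum_{e\ni v}U_e^2/\lambda_e^2\Big)\le\sum_{e\ni v}w_e .$$
Thus $\Phi(X)\le2\sum w_e$. Apply Lemma 7 to both restrictions with $K=\lfloor k/2\rfloor+1\ge(k+1)/2$. Multiply the results entrywise by $\lambda$, add them, and use (2).

(b) Apply Lemma 6 to the restrictions of $U/\lambda$ to $F\cap P_1$ and $F\cap P_2$, with $\sigma=1$ and $a_e=0$. Then use (2). ∎

## 4. Proofs of Theorems 1 and 2

### 4.1 The program is a relaxation

For $p\ge2$ and every matrix $E$,
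$$\|(E_e)_e\|_{\ell_p}\le[E]_p\le\|E\|_p.\tag{3}$$
The first inequality compares $\ell_p$ and $\ell_2$ within each row. For the second, the squared row norms form the diagonal of $EE^\top$. By Schur's theorem this diagonal is majorized by the eigenvalues, and $p/2\ge1$. Columns are treated in the same way.

Suppose $\|A-S\|_p\le t$. Take $B=S$ and let $w$ be the indicator of $\operatorname{supp}S$. Then $V_e=(A_e-S_e)^2$, and $A$ agrees with $A-S$ wherever $w_e=0$. By (3), the pair is $t$-feasible. Hence $\operatorname{sp}^*_p(A,t)\le\operatorname{sp}_p(A,t)$.

### 4.2 Rounding with error $(1+\delta)t$

Let $(B,w)$ be $t$-feasible. Put $H=\{e:w_e\ge3/4\}$, and let $L$ be its complement. On $L$, the first expression in (1) gives $B_e^2/w_e\le4V_e$. Thus $[B_L/\sqrt w]_p\le2t$.

For every integer $k\ge0$, Lemma 8(a) gives a matrix $S_L$ supported in $L$ with
$$\operatorname{nnz}(S_L)\le k,\qquad\|B_L-S_L\|_p\le8C_1t\sqrt{w(L)/(k+1)}.\tag{4}$$
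Take $k=\lfloor64C_1^2w(L)/\delta^2\rfloor$ and $S=B_H+S_L$. Then $\|A-S\|_p\le(1+\delta)t$. Since $|H|\le\frac43w(H)$, we have $\operatorname{nnz}(S)\le C\delta^{-2}\sum w_e$. This proves the third inequality of Theorem 1.

### 4.3 Rounding within the budget

To respect the budget exactly, we must also delete some entries of $B_H$. The next lemma selects the candidates.

**Lemma 9.** Let $x\in[0,1]^{m\times n}$ have integer sum. One can find $F\subseteq\operatorname{supp}x$ with $|F|=\sum x_e$ and
$$[A_F]_p\le[\sqrt x\circ A]_p+\mu.$$
Here $\mu=(\sum x_e|A_e|^p)^{1/p}$ for $p<\infty$, and $\mu=\max\{|A_e|:x_e>0\}$ for $p=\infty$. An empty maximum is zero.

*Proof.* For each line $v$ and $\theta\ge0$, let $T_{v,\theta}=\{e\in\operatorname{supp}x:\ e\ni v,\ A_e^2>\theta\}$. Consider the polytope of vectors $x'\in[0,1]^{\operatorname{supp}x}$ satisfying
$$\sum x'_e=\sum x_e,\qquad x'(T_{v,\theta})\le\lceil x(T_{v,\theta})\rceil\quad\text{for all }v,\theta.$$
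It contains $x$.

The row sets, together with the whole ground set, form a laminar family: any two are nested or disjoint. So do the column sets. The incidence matrix of a union of two laminar families is totally unimodular [S, Theorem 41.11], so the polytope is integral.

Take a vertex, minimizing $\sum x'_e|A_e|^p$ if $p<\infty$. It is the indicator of a set $F$ with $\|(A_e)_{e\in F}\|_{\ell_p}\le\mu$. Let $M_v$ be the largest absolute entry in line $v$ of $A_F$. Then
$$\sum_{e\in F,\ e\ni v}A_e^2=\int_0^{M_v^2}|F\cap T_{v,\theta}|\,d\theta\le\int_0^{M_v^2}\big(x(T_{v,\theta})+1\big)\,d\theta\le\sum_{e\ni v}x_eA_e^2+M_v^2 .$$
The vector $(M_v)$ has $\ell_p$-norm at most $\mu$ over the rows, and also over the columns. Take square roots and apply the triangle inequality. ∎

Now let $(B,w)$ be $t$-feasible with $\sum w_e\le s$, where $s$ is an integer. Put $z_e=1-w_e$ and $\ell=\lfloor z(H)\rfloor$. Define $x_e=4z_e\ell/z(H)$ on $H$ and $x_e=0$ elsewhere. Then $\sum x_e=4\ell$, and $x_e\le4z_e\le1$ on $H$.

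The second expression in (1) gives $x_eA_e^2\le4V_e$, so $[\sqrt x\circ A]_p\le2t$. Constraint (R3) gives $\mu\le2t$. Lemma 9 therefore provides $F\subseteq H$ with $|F|=4\ell$ and $[A_F]_p\le4t$. By (3) and (R1),
$$[B_F]_p\le[A_F]_p+[A-B]_p\le5t.$$
Lemma 8(b) gives $y$ supported in $F$, with at least $\ell$ coordinates equal to $-1$, such that $\|y\circ B\|_p\le520t$.

Take $S_L$ from (4) with $k=\lfloor w(L)\rfloor$, and set
$$S=S_L+B_H+y\circ B .$$
Then $\|A-S\|_p\le(521+8C_1)t$. Each negative sign cancels an entry of $B_H$, so
$$\operatorname{nnz}(S)\le\lfloor w(L)\rfloor+|H|-\lfloor z(H)\rfloor<w(L)+w(H)+1\le s+1 .$$
Hence $\operatorname{nnz}(S)\le s$. This completes the proof of Theorem 1. ∎

### 4.4 Running time

If $\operatorname{nnz}(A)\le s$, return $A$. Otherwise let $a>0$ be the $(s+1)$-st largest absolute entry, so that $a\le\operatorname{opt}_p(A,s)\le\sqrt{mn}\,a$. Try $t=a(1+\delta)^j$ for $j=0,1,\dots$.

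Put $M=2\sum|A_e|$, which bounds the entries of an optimal sparsifier. Consider the nonempty rational polytope
$$0\le w\le1,\qquad \sum w_e\le s,\qquad|B_e|\le Mw_e,\qquad w_e=1\ \text{ if }|A_e|>t.$$
On it, $B_e^2/w_e=\max_{|u|\le M}(2uB_e-u^2w_e)$, and the right side is globally convex and Lipschitz. So the ellipsoid method [GLS], run in the affine hull of the polytope, minimizes
$$\max\Big\{\|A-B\|_p/t,\ \ [\sqrt V]_p^2/t^2,\ \ \sum_e(1-w_e)|A_e|^p/t^p\Big\}$$
to additive error $\delta/2$ in polynomial time. The last term is omitted for $p=\infty$.

By Section 4.1, the minimum is at most 1 once $t\ge\operatorname{opt}_p(A,s)$. Stop at the first $t$ for which a value at most $1+\delta$ is certified. The resulting pair is $(1+\delta)^2\operatorname{opt}_p(A,s)$-feasible. Round it by Section 4.2 or 4.3, and rescale $\delta$.

The rounding uses at most one linear program and $O(\log (2mn))$ calls to Lemma 6. Its scale factors, thresholds and costs $|A_e|^p$ can be replaced by rational upper bounds within a factor $1.01$, which changes only the constants. Each round multiplies entries by $0$, $1$ or $2$, so bit lengths stay polynomial. This proves Theorem 2. ∎

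## 5. Hardness for $p<2$: proof of Theorem 4

We show that random sign matrices cannot be sparsified, while matrices built from LWE samples can. Put $c=1/100$.

**Lemma 10.** Let $r=\lfloor cn\rfloor$. With probability $1-o(1)$, a uniform $A\in\{\pm1\}^{n\times n}$ satisfies $\sigma_{r+1}(A-S)>c\sqrt n$ for every $S$ with $\operatorname{nnz}(S)\le cn^2$. Here $\sigma_j$ denotes the $j$-th largest singular value. For such $A$ and every $p>0$,
$$\operatorname{opt}_p(A,cn^2)\ge c^{1+1/p}\,n^{1/p+1/2}.$$

*Proof.* If the property fails, then $A=S+L+E$ with $\operatorname{rank}L\le r$ and $\|E\|_2^2\le c^2n^2$. At most $c^2n^2$ entries of $E$ have absolute value at least 1. Thus $A_eL_e>0$ at all but $2cn^2$ positions. After slightly perturbing the factors of $L=XY^\top$, where $X,Y\in\mathbb R^{n\times r}$, we may also assume that $L$ has no zero entry.

Warren's theorem [W] says that $M$ real polynomials of degree at most $d$ in $k\le M$ variables have at most $(4edM/k)^k$ sign patterns without zeros. So $L$ has at most $(4en/r)^{2nr}$ possible sign patterns. With $H_2$ the binary entropy, the number of failing matrices is at most
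$$2^{\,n^2(2c\log_2(4e/c)+H_2(2c))}\le2^{n^2/2}.\qquad∎$$

Let $q=2^b$. Define $h:\mathbb Z_q\to\{\pm1\}$ to be $1$ on $\{0,\dots,q/2-1\}$ and $-1$ elsewhere.

**Lemma 11.** Let $0<\eta<1/2$. There are a real matrix $f$ indexed by $\mathbb Z_q^N\times\mathbb Z_q^N$ and an explicit integer $R>N$, with
$$\log R=O\big(b^2\sqrt{N\log(2b/\eta)}\,\log N\big),$$
such that $\operatorname{rank}f\le R$, all $|f(x,y)|\le R$, and $f(x,y)=h(\langle x,y\rangle)$ for at least a $1-\eta$ fraction of pairs.

*Proof.* Expand $x=\sum_{i<b}2^ix^{(i)}$ and $y=\sum_{j<b}2^jy^{(j)}$ into 0/1 vectors. The value $h(\langle x,y\rangle)$ is a $\pm1$-valued function $g$ of the $b^2$ integer inner products $T_{ij}=\langle x^{(i)},y^{(j)}\rangle$.

For uniform $x,y$, each $T_{ij}$ is binomial with parameters $N$ and $1/4$. Let $I$ be the set of integers in $[0,N]$ within $\sqrt{N\ln(2b^2/\eta)}$ of $N/4$, and let $D=|I|$. By Hoeffding's inequality, all $T_{ij}$ lie in $I$ with probability at least $1-\eta$. On that event, $g$ equals its Lagrange interpolant
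$$f=\sum_{u\in I^{b\times b}}g(u)\prod_{i,j}\ \prod_{u'\in I\setminus\{u_{ij}\}}\frac{T_{ij}-u'}{u_{ij}-u'} .$$
As a matrix in $(x,y)$, each factor has rank at most $N+1$ and entries bounded by $N$. Rank is submultiplicative under entrywise products. So the rank and the entries of $f$ are both bounded by $(D(N+1)^{D-1})^{b^2}\le R:=(N+1)^{Db^2}$. ∎

*Proof of Theorem 4.* In (a) take $q=2$ and $\eta=c/(30\beta)$. In (b) take $\eta=N^{-a}$. Suppose the noise rate is at most $\eta$. With $R$ from Lemma 11, set
$$n=R^{\lceil2(1+1/p)/\gamma\rceil},\qquad s=\lfloor30\eta n^2\rfloor .$$
For large $N$ we have $\beta s\le cn^2$. In (b) this holds because $\log n=o(N)$.

Consider the test that runs the assumed algorithm on $(A,s)$ and accepts if $v\le n^{1/p+1/2-\gamma/2}$. By Lemma 10, it accepts a uniform sign matrix with probability at most $1/3+o(1)$.

Now draw independent uniform $x_1,\dots,x_n,y_1,\dots,y_n\in\mathbb Z_q^N$ and independent noise terms $\xi_{ij}$. Put
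$$A_{ij}=h(\langle x_i,y_j\rangle+\xi_{ij}),\qquad E_{ij}=f(x_i,y_j).\tag{5}$$
Given $y_j$, the residue $\langle x_i,y_j\rangle$ is uniform unless all coordinates of $y_j$ are even. A shift by $\xi$ changes $h$ on at most $2|\xi|$ residues. Therefore
$$\Pr[A_{ij}\ne E_{ij}]\le2\eta+2^{-N}\le3\eta.$$
By Markov's inequality, $\operatorname{nnz}(A-E)\le s$ with probability at least $9/10$. In that case,
$$\operatorname{opt}_p(A,s)\le\|E\|_p\le R^{1/p}\|E\|\le R^{1+1/p}\,n\le n^{1+\gamma/2}.$$
So the test accepts the matrix (5) with probability at least $\frac9{10}\cdot\frac23=\frac35$. The two acceptance probabilities differ by at least $1/4$ for large $N$.

Finally we use a hybrid argument. Given $n$ challenge samples $(x_i,z_i)$, choose $j\in\{1,\dots,n\}$ uniformly. Generate the columns before $j$ as in (5), using our own secrets and noise. Let column $j$ be $(h(z_i))_i$, and let the later columns be uniform. By telescoping, the test has advantage at least $1/(4n)$ between LWE samples and uniform samples.

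Replacing each $z_i$ by $z_i+\langle x_i,y'\rangle$, for one fresh uniform $y'$, rerandomizes the secret. With fresh samples we can therefore run independent trials. Comparing $O(n^2)$ trials on challenge samples with $O(n^2)$ trials on our own uniform samples decides LWE with probability at least $2/3$. The total time is $n^{O(1)}=R^{O(1)}$, which gives both stated bounds. ∎

## 6. Proof of Theorem 3

A *$P_3$-factor* of a graph is a spanning subgraph whose components are paths on three vertices. Deciding whether one exists is NP-complete [KH].

Replacing an edge $uv$ by a path $u,a,b,c,v$ preserves the answer. A factor that avoids $uv$ extends by $abc$. A factor containing the path $uvx$ extends by using $uab$ and $cvx$ in its place. Conversely, the path containing $b$ is $abc$, $uab$ or $bcv$, and in each case one of these operations can be reversed. Subdividing every edge in this way, we may assume the graph is bipartite with girth at least 12.

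Let the graph have $\nu$ vertices and $\mu$ edges. Let $A$ be its biadjacency matrix and $s=\mu-2\nu/3$. We may assume $s$ is a nonnegative integer, since otherwise there is no factor.

If a factor exists, let $S$ consist of all the other edges. Then $\operatorname{nnz}(S)=s$ and $\|A-S\|=\sqrt2$.

Conversely, suppose $\operatorname{nnz}(S)\le s$ and $\|A-S\|<\varphi=(1+\sqrt5)/2$. Let $K$ be the set of edges where $S$ vanishes, and $T$ the set of non-edges where it does not. The budget gives $|K|-|T|\ge2\nu/3$.

Since $\sqrt3>\varphi$, the graph $K$ has maximum degree at most 2. The endpoints of every three-edge path in $K$ form a position in $T$. Otherwise $A-S$ would contain $\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$, whose norm is $\varphi$. By the girth bound, distinct paths give distinct positions.

For each component of $K$, subtract its number of three-edge paths from its number of edges. The result is 0 for a cycle or an isolated vertex, 1 for a single edge, and 2 for a longer path. This is at most two thirds of the number of vertices, with equality only for $P_3$. Since $|K|-|T|\ge2\nu/3$, the graph $K$ is a $P_3$-factor. ∎

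## 7. Proof of Theorem 5

By definition, $\Phi(A)\le2\operatorname{ns}(A)\|A\|_2^2$. The upper bound now follows from Lemma 7.

For the lower bound, let $M$ be the largest power of two not exceeding $\min\{n/2,\ kr/(4096\epsilon^2)\}$. Then $M\ge\max(k,r)/4$. Put $d=\sqrt{kr/(256M)}$, so that
$$16\epsilon^2\le d^2\le\min(k,r)/64 .$$
Let $h$ be the least element of $\{1,2,4,\dots\}$ with $h\ge4d^2$. Then $h\le M$. Either $h=1$ or $h<8d^2$, and in both cases $\epsilon\sqrt h\le d/4$.

Let $G$ be the Kronecker product of an $h\times h$ Hadamard matrix and the all-ones matrix of order $M/h$. It has $h$ nonzero singular values, all equal to $M/\sqrt h$. With $\alpha=2d/\sqrt k\le1/4$, define
$$A_0=\frac dMG+\alpha\operatorname{diag}(G),\qquad A=[1]\oplus A_0\oplus0\in\mathbb R^{n\times n}.$$

This matrix has the required parameters:

- $\|A_0\|\le d/\sqrt h+\alpha\le3/4$, so $\|A\|=1$.
- $\|A_0\|_2\le d+\alpha\sqrt M\le\sqrt r/4$, so $\operatorname{sr}(A)\le1+r/16\le r$.
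- Each line of $A_0$ has $\ell_1$-norm $d+\alpha\le\sqrt k\,\alpha$ and $\ell_2$-norm at least $\alpha$, so $\operatorname{ns}(A)\le k$.

Suppose $\|A-S\|\le\epsilon$. Let $E$ be the block of $A-S$ corresponding to $A_0$, and let $s$ count the nonzero entries of $S$ in that block. Wherever $S$ vanishes, $G_eE_e\ge d/M$. Also $\|E\|_2\le\epsilon\sqrt M$. Cauchy–Schwarz and trace duality give
$$\frac dM(M^2-s)-\epsilon\sqrt{sM}\ \le\ \langle G,E\rangle\ \le\ \|G\|_1\|E\|\le\epsilon M\sqrt h\le\frac{dM}4 .$$
So either $s>M^2/4$, or $s\ge d^2M/(4\epsilon^2)=kr/(1024\epsilon^2)$. Since $M^2\ge\min\{n^2/16,\ kr/(8192\epsilon^2)\}$, the claim follows. ∎

## 8. Further consequences

**A simpler criterion for the spectral norm.** Let $\|A\|=1$ and $\epsilon\le1$, and put $\Phi_\epsilon=\min\{\Phi(B):\|A-B\|\le\epsilon\}$. Cauchy–Schwarz gives $\Phi(S)\le2\operatorname{nnz}(S)\|S\|^2$. Together with Lemma 7, this yields
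$$\Phi_\epsilon/8\le\operatorname{sp}_\infty(A,\epsilon),\qquad\operatorname{sp}_\infty(A,\epsilon+\delta)\le C\,\Phi_\epsilon/\delta^2 .$$
At constant accuracy, a matrix is thus sparsifiable exactly when it is close to one whose lines have small total squared $\ell_1$-norm.

**Several norms at once.** The rounding in Section 4.2 does not depend on $p$. Suppose one matrix with $s$ entries has error at most $t_p$ for each $p$ in a given finite subset of $[2,\infty]$. Intersecting the programs and rounding gives one matrix with $O(s/\delta^2)$ entries and errors at most $(1+\delta)t_p$ for all these $p$.

**The case left open in [KS].** Their separation between the $p$- and $q$-norms omits $0<q<\min(p,1)$. Let $0<q<p$. Take a sign matrix $B$ as in Lemma 10 with $\|B\|=O(\sqrt n)$, which a random sign matrix satisfies with high probability. Add $n^{1/q+1/2}$ to one entry. That entry alone approximates the result with relative error $O(n^{1/p-1/q})$ in the $p$-norm. By Lemma 10, every matrix with at most $cn^2-1$ entries has relative error $\Omega_q(1)$ in the $q$-norm.

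We leave open whether Theorem 2 can be achieved in nearly linear time, and whether Theorem 4 can be based on P ≠ NP alone.
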